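# Rouquier dimension below the diagonal dimension, and Orlov's conjecture for ruled surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth projective variety satisfies
$$\operatorname{Rdim}X\le\max(\dim X,\ \operatorname{Ddim}X-1),$$
where Rdim and Ddim are the Rouquier and diagonal dimensions. We deduce Orlov's conjecture $\operatorname{Rdim}X=\dim X$ for all rational and ruled surfaces, for all blow-ups of $\mathbb P^n$ in finitely many distinct points, and for all products of two curves and all abelian surfaces defined over $\overline{\mathbb Q}$. For an arbitrary smooth projective surface, we prove the conjectured bound for all complexes of any fixed cohomological amplitude.

## 1. Introduction

We work over an algebraically closed field $k$. For an object $G$ of a triangulated category, let $\langle G\rangle_1$ consist of the summands of finite sums of shifts of $G$. Let $\langle G\rangle_m$ consist of the summands of iterated extensions of $m$ objects of $\langle G\rangle_1$. The *Rouquier dimension* is the least $m$ such that some $\langle G\rangle_{m+1}$ is the whole category.

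Let $X$ be smooth and projective of dimension $n$. We write $\operatorname{Rdim}X$ for the Rouquier dimension of $D^b(X)=D^b(\operatorname{coh}X)$. The *diagonal dimension* $\operatorname{Ddim}X$ is the least $m$ such that $\mathcal O_\Delta\in\langle P\boxtimes Q\rangle_{m+1}$ for some $P,Q\in D^b(X)$. By [Ro, BF],
$$n\le \operatorname{Rdim}X\le\operatorname{Ddim}X\le 2n. \tag{1}$$

**Conjecture** (Orlov [Or1])**.** $\operatorname{Rdim}X=n$.

Olander [Ol1] proved the analogous equality for regular quasi-affine schemes. There the single object $\mathcal O_X$ generates the standard $t$-structure, whose heart has homological dimension $n$. Bhaduri, De Deyn, Hrbek, Lank and Manali-Rahul [BDHLM] showed that on a proper variety of positive dimension no single compact object generates the standard $t$-structure. That route to the conjecture is therefore closed for projective varieties. We develop two substitutes for it.

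### Previous results

The conjecture is known in the following projective cases, among others:

- projective spaces, quadrics and Grassmannians [Ro];
- curves [Or1];
- del Pezzo surfaces and some other varieties with tilting bundles [BF];
- toric varieties [FH, HHL];
- some Fermat-type varieties and their products [BFK];
- certain log Calabi–Yau surfaces, by mirror symmetry [BC];
- blow-ups of $\mathbb P^2$ in at most nine arbitrary distinct points, and of $\mathbb P^n$ in at most three [Pi].

To my knowledge it was open for arbitrary rational surfaces, and for arbitrary products of two elliptic curves over $\overline{\mathbb Q}$. The middle inequality of (1) cannot suffice in general, because curves of positive genus have diagonal dimension $2$ [Ol2].

### New results

**Theorem A.** *Let $\mathcal T$ be the perfect derived category of a smooth proper dg algebra. Let $d\ge1$ be an integer such that $d\ge\operatorname{Ddim}\mathcal T$ and $d$ is greater than the upper Serre dimension of $\mathcal T$. Then $\operatorname{Rdim}\mathcal T\le d-1$. In particular, every smooth projective variety satisfies*
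$$\operatorname{Rdim}X\le\max(\dim X,\ \operatorname{Ddim}X-1).$$

Thus Orlov's conjecture holds whenever $\operatorname{Ddim}X\le n+1$. Elagin and Lunts [EL] conjecture that Rouquier dimension is at most Serre dimension when the upper and lower Serre dimensions agree. Theorem A proves this whenever the Serre dimension $s$ is nonnegative and $\operatorname{Ddim}\le s+1$.

Theorem A also gives $\operatorname{Rdim}X\le 2n-1$ for all $n\geq 1$. Khromenkov [Kh] has results on generation in $2n-1$ steps by powers of an ample line bundle, and I claim no priority for this particular corollary.

**Theorem B.** *Orlov's conjecture holds for:*

1. *every smooth projective surface birational to $C\times\mathbb P^1$ for a curve $C$, and in particular every rational surface;*
2. *the blow-up of $\mathbb P^n$ in any finite set of distinct points;*
3. *over $\mathbb C$, every smooth projective surface admitting a surjective morphism from a product of two smooth projective curves defined over $\overline{\mathbb Q}$;*
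4. *every complex abelian surface defined over $\overline{\mathbb Q}$, and its Kummer K3 surface.*

*Moreover, a complex abelian $n$-fold defined over $\overline{\mathbb Q}$ has $\operatorname{Rdim}\le\lceil 3n/2\rceil-1$.*

The last theorem applies to every variety of dimension at least two.

**Theorem C.** *Let $X$ be smooth and projective of dimension $n\ge2$. For each $a\ge0$ there is $G_a\in D^b(X)$ such that $\langle G_a\rangle_{2n-1}$ contains every object of $D^b(X)$ whose cohomology sheaves lie in an interval of length $a$.*

On a surface this gives three layers, the number Orlov predicts. For example, all coherent sheaves on any smooth projective surface lie in a single $\langle G\rangle_3$.

I do not prove the full conjecture. For surfaces, what remains is exactly to make $G_a$ independent of $a$.

### Ghosts

A morphism $f$ is a *$G$-ghost* if $\operatorname{Hom}(G[i],f)=0$ for all $i$. We use the standard ghost lemma and its converse.

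- If $A\in\langle G\rangle_m$, then every composite of $m$ $G$-ghosts starting at $A$ is zero.
- Conversely, in an Ext-finite category, if all such composites vanish then $A\in\langle G\rangle_m$.

For the converse, map $A$ to the cone of the evaluation map $\bigoplus_i\operatorname{Hom}(G[i],A)\otimes G[i]\to A$, and do this $m$ times. If the composite vanishes, then $A$ is a summand of its fibre, which lies in $\langle G\rangle_m$.

## 2. Proof of Theorem A

A *kernel* is a perfect bimodule; for $D^b(X)$ it is an object of $D^b(X\times X)$. We use the same letter for a kernel and its functor, and write $\Delta$ for the diagonal kernel. Diagonal dimension is defined with product kernels $P\boxtimes Q^\vee$, as for varieties.

Let $S$ be the Serre functor. The upper Serre dimension [EL] is the infimum of the real numbers $s$ with the following property: for all objects $Y,Y'$ there is a constant $c$ such that
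$$\operatorname{Hom}(Y,S^jY'[i])=0\qquad\text{for } j\ge0,\ \ i<-sj-c. \tag{2}$$
For $D^b(X)$ it equals $n$, since $S=-\otimes\omega_X[n]$.

We will find $G'$ such that every composite of $d$ $G'$-ghosts vanishes. The idea is to filter Hom spaces rather than objects. Each ghost raises the filtration, and $d$ ghosts raise it further than Serre duality allows.

### Step 1. A natural factorization

Choose $G$ with $\Delta\in\langle L\rangle_{d+1}$, where $L=G\boxtimes G^\vee$. Put $H_i(A)=\operatorname{Hom}(G[i],A)$, so that
$$L(A)=\bigoplus_iH_i(A)\otimes G[i].$$
Complete the evaluation map to a triangle of kernels
$$L\xrightarrow{\epsilon}\Delta\xrightarrow{\alpha}K\xrightarrow{\partial}L[1].$$
Let $\alpha^t:\Delta\to K^t$ be the composite of the maps $\alpha K^r:K^r\to K^{r+1}$ for $0\le r<t$.

For every kernel $N$ we have $\operatorname{Hom}(L[i],N)=H_i(N(G))$. Each $\alpha_A$ is a $G$-ghost, so each $\alpha K^r$ is an $L$-ghost. The ghost lemma gives $\alpha^{d+1}=0$. Hence there is a morphism of kernels $\iota:\Delta\to LK^d$ with
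$$\alpha^d=(\epsilon K^d)\circ\iota. \tag{3}$$
In particular, $\iota_A$ is natural in $A$.

### Step 2. A filtration

Choose $s<d$ satisfying (2), and a positive integer $M$ with $M(d-s)>1$. Put $\Phi=S^{-1}[d]$. For $u\in\mathbb Z$, let $\mathcal G_u$ consist of the finite direct sums of the objects
$$\Phi^jG[a],\qquad j\ge0,\quad a\in\mathbb Z,\quad j+Ma\ge u .$$
Then
$$\mathcal G_{u+1}\subset\mathcal G_u,\qquad \mathcal G_u[1]=\mathcal G_{u+M},\qquad S^{-1}\mathcal G_{u+dM}\subset\mathcal G_{u+1}. \tag{4}$$

By Serre duality, $\operatorname{Hom}(G,\Phi^jG[a])$ is dual to $\operatorname{Hom}(G,S^{j+1}G[-dj-a])$. If it is nonzero, (2) gives $a\le-(d-s)j+c'$ for a constant $c'$. Hence
$$j+Ma\le-\bigl(M(d-s)-1\bigr)j+Mc'.$$
We obtain the following finiteness property.

> **(F)** For each $u$, only finitely many pairs $(j,a)$ with $j\ge0$ and $j+Ma\ge u$ have $\operatorname{Hom}(G,\Phi^jG[a])\ne0$. For $u\gg0$ there are none.

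For a linear functor $E$ from $\mathcal T$ to vector spaces, define
$$F^uE(A)=\sum_{Y\in\mathcal G_u,\ z:Y\to A}\operatorname{im}E(z).$$
Natural transformations preserve these decreasing filtrations. The subspace $F^uH_i(A)$ consists of the maps $G[i]\to A$ that factor through an object of $\mathcal G_u$. It is all of $H_i(A)$ for $u\le Mi$, and it is zero for $u\gg0$ by (F).

Put $E^t_i=H_i\circ K^t$. We always filter $E_i^t(A)$ as the value at $A$ of the functor $E^t_i$. The surjection $H_i(LA)\to H_i(A)$ has the natural section $x\mapsto x\otimes\mathrm{id}$. By induction on $t$, the functor $E^t_i$ is therefore a summand of a finite sum of functors $H_l$. So its filtration is also finite, exhaustive and separated.

**Lemma 2.1.** *There is an object $G'$, having $G$ as a summand, with the following property. Let*
$$D\xrightarrow{p}B\xrightarrow{f}B'\xrightarrow{q}D[1]$$
*be a triangle in which $f$ is a $G'$-ghost. Then for all $i$ and $u$:*

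*(a) $F^uH_i(D)\to F^uH_i(B)$ is surjective;*

*(b) if $x\in H_i(B')$ and $qx\in F^uH_i(D[1])$, then $x\in F^uH_i(B')$.*

*Proof.* By shifting, assume $i=0$. For a $G$-ghost $f$, the map $p$ is surjective on $H_0$ and $q$ is injective on $H_0$. This settles the values of $u$ for which the functor $F^uH_0$ is $0$ or $H_0$. Only finitely many values remain.

For each remaining $u$, property (F) gives a map $G\to Z_u$, with $Z_u\in\mathcal G_u$, through which every map from $G$ to an object of $\mathcal G_u$ factors. Let $W_u$ be its fibre. Then
$$F^uH_0=\operatorname{im}\bigl(\operatorname{Hom}(Z_u,-)\to H_0\bigr)=\ker\bigl(H_0\to\operatorname{Hom}(W_u,-)\bigr).$$
Take $G'=G\oplus\bigoplus_u(Z_u\oplus W_u)$. Then $p$ is surjective on $\operatorname{Hom}(Z_u,-)$, which gives (a). Also $q$ is injective on $\operatorname{Hom}(W_u,-)$, which gives (b). ∎

### Step 3. Ghosts raise the filtration

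Fix $G'$-ghosts
$$A=B_0\xrightarrow{f_1}B_1\to\cdots\xrightarrow{f_d}B_d .$$

**Lemma 2.2.** *For $0\le t\le d$ there is $\psi_t:K^tA\to B_t$ such that $\psi_t\alpha^t_A=f_t\cdots f_1$ and*
$$\psi_t\circ F^uE^t_i(A)\subset F^{u+tM}H_i(B_t)\quad\text{for all }i,u.$$

*Proof.* Take $\psi_0=\mathrm{id}$. Given $\psi_t$, complete $f_{t+1}$ to a triangle as in Lemma 2.1. Choose bases of the spaces $E_i^t(A)$ adapted to their filtrations. By Lemma 2.1(a), composition with $\psi_t$ lifts to linear maps
$$\sigma_i:E^t_i(A)\to H_i(D)\quad\text{with}\quad\sigma_i(F^u)\subset F^{u+tM}.$$
Together they define $\sigma:LK^tA\to D$ with $p\sigma=\psi_t\epsilon$. Complete this square to a morphism of triangles:
$$\begin{array}{ccccccc}
LK^tA&\xrightarrow{\epsilon}&K^tA&\xrightarrow{\alpha}&K^{t+1}A&\xrightarrow{\partial}&LK^tA[1]\\
\downarrow{\scriptstyle\sigma}&&\downarrow{\scriptstyle\psi_t}&&\downarrow{\scriptstyle\psi_{t+1}}&&\downarrow{\scriptstyle\sigma[1]}\\
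D&\xrightarrow{p}&B_t&\xrightarrow{f_{t+1}}&B_{t+1}&\xrightarrow{q}&D[1].
\end{array}$$
The middle square gives $\psi_{t+1}\alpha_A^{t+1}=f_{t+1}\cdots f_1$.

Let $x\in F^uE_i^{t+1}(A)$. Since $\partial$ is natural in $A$,
$$\partial x\in\bigoplus_lF^uE^t_l(A)\otimes\operatorname{Hom}(G[i],G[l+1]).$$
Hence $q\psi_{t+1}x=\sigma[1]\partial x$ factors through an object of $\mathcal G_{u+tM}[1]=\mathcal G_{u+(t+1)M}$. By Lemma 2.1(b), so does $\psi_{t+1}x$. ∎

### Step 4. Serre duality

Choose bases of the spaces $E^d_i(A)$ adapted to their filtrations, and write
$$\iota_A=\sum_xx\otimes y_x .$$
Here $x:G[i]\to K^dA$ runs through the basis vectors, and $y_x:A\to G[i]$. By (3) and Lemma 2.2,
$$f_d\cdots f_1=\sum_x\psi_d\circ x\circ y_x .$$
We show that every term is zero. Fix a basis vector $x$, and let $u$ be the integer with $x\in F^u\setminus F^{u+1}$.

Let $z:Y\to A$ be any map with $Y\in\mathcal G_{u+1}$. Naturality of $\iota$ gives
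$$\iota_Az=LK^d(z)\circ\iota_Y\in\bigoplus_iF^{u+1}E^d_i(A)\otimes\operatorname{Hom}(Y,G[i]).$$
Taking the coefficient of $x$, we get
$$y_xz=0. \tag{5}$$

By Lemma 2.2, $\psi_dx$ factors through a map $w:G[i]\to Y'$ with $Y'\in\mathcal G_{u+dM}$. By (4) we have $S^{-1}Y'\in\mathcal G_{u+1}$. So (5) gives $wy_xz=0$ for every $z:S^{-1}Y'\to A$. The Serre pairing
$$\operatorname{Hom}(A,Y')\times\operatorname{Hom}(S^{-1}Y',A)\to\operatorname{Hom}(S^{-1}Y',Y')\to k$$
is perfect. Therefore $wy_x=0$, and so $\psi_dxy_x=0$.

Thus every composite of $d$ $G'$-ghosts vanishes, and $\mathcal T=\langle G'\rangle_d$. For a variety, take $d=\max(n+1,\operatorname{Ddim}X)$. This proves Theorem A. ∎

## 3. Ruled surfaces and blow-ups

The next criterion is a relative form of arguments of Rouquier [Ro] and Ballard–Favero [BF].

**Proposition 3.1.** *Let $X$ be smooth and projective of dimension $n$. Let $f:X\to Y$ be a morphism to a projective variety with an ample line bundle $\mathcal O_Y(1)$. Let $T\in D^b(X)$, let $b\geq 0$, and write $(j)$ for the twist by $f^*\mathcal O_Y(j)$. Assume that:*

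*(i) the objects $T(j)$, $j\in\mathbb Z$, generate $D^b(X)$ as a thick subcategory;*

*(ii) $R^if_*(T\otimes T^\vee)=0$ for $i>0$;*

*(iii) $H^i(X,T\otimes T^\vee\otimes\omega_X^{-1}(j))=0$ for all $i>b$ and all $j$.*

*Then $\operatorname{Ddim}X\le n+b$. In particular, if $b=1$ then $\operatorname{Rdim}X=n$.*

*Proof.* Put $\mathbb T_j=T(-j)\boxtimes T^\vee(-j)$. For $N\in D^b(X\times X)$, put
$$h(N)=R(f\times f)_*(\mathbb T_0^\vee\otimes N).$$
By (ii), the complexes $h(\mathcal O_\Delta)$ and $h(\mathbb T_j)$ lie in $D^{\le0}$.

Suppose $h(N)\in D^{\le0}$. By Serre's theorems, for $j\gg0$ the space $\operatorname{Hom}(\mathbb T_j,N)$ is the space of global sections of $\mathcal H^0(h(N))(j,j)$, and it generates that sheaf. So the cone $N'$ of $\operatorname{Hom}(\mathbb T_j,N)\otimes\mathbb T_j\to N$ has $h(N')\in D^{\le-1}$. Starting from $N_0=\mathcal O_\Delta$, we obtain triangles
$$\mathbb T_{j_t}^{\oplus r_t}[t]\to N_t\to N_{t+1},\qquad h(N_t)\in D^{\le-t}.$$

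For all $i,j$ we have
$$\operatorname{Hom}(T(i)\boxtimes T^\vee(j),N_t[l])=0\quad\text{for }l>2\dim Y-t.$$
By (i) and [BVdB], these external products generate $D^b(X\times X)$ as a thick subcategory. Hence $\operatorname{Hom}(\mathcal O_\Delta,N_t)=0$ for $t\gg0$.

Duality for the diagonal embedding gives
$$\operatorname{Hom}(\mathcal O_\Delta,\mathbb T_j[t])=H^{t-n}\bigl(X,T\otimes T^\vee\otimes\omega_X^{-1}(-2j)\bigr),$$
which vanishes for $t>n+b$. For such $t$, the map $\operatorname{Hom}(\mathcal O_\Delta,N_t)\to\operatorname{Hom}(\mathcal O_\Delta,N_{t+1})$ is therefore injective.

It follows that $\mathcal O_\Delta\to N_{n+b+1}$ is zero. So $\mathcal O_\Delta$ is a summand of an iterated extension of the objects $\mathbb T_{j_t}^{\oplus r_t}[t]$ for $0\le t\le n+b$. This proves the bound on $\operatorname{Ddim}X$. The last assertion follows from Theorem A and (1). ∎

### Proof of Theorem B(1)

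The case of $\mathbb P^2$ is known [Ro]. Every other surface in question is an iterated blow-up of a $\mathbb P^1$-bundle over a smooth projective curve $C$. So there is $f:X\to C$ with one-dimensional fibres, general fibre $\mathbb P^1$, and $Rf_*\mathcal O_X=\mathcal O_C$. We construct $T$ following Van den Bergh [VdB].

Let $\mathcal M$ be very ample on $X$. Choose a vector bundle $W$ on $C$ with a surjection $W\to R^1f_*\mathcal M^{-1}$. Since $C$ is a curve, the Leray spectral sequence lifts this surjection to an extension
$$0\to\mathcal M^{-1}\to E\to f^*W\to0 .$$
Then $R^1f_*E=0$. Put $T=\mathcal O_X\oplus E$. We check the three conditions with $b=1$.

*Condition (i).* Suppose $B\in D_{\rm qc}(X)$ is right orthogonal to all shifts of all $T(j)$. Then $Rf_*(T^\vee\otimes B)=0$, and so $Rf_*B=Rf_*(\mathcal M\otimes B)=0$. Locally on $C$, two sections generate $\mathcal M$, giving an exact sequence
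$$0\to\mathcal O\to\mathcal M^{\oplus2}\to\mathcal M^{2}\to0.$$
Hence $Rf_*(\mathcal M^j\otimes B)=0$ for all $j$, and $B=0$. Thus the $T(j)$ are compact generators of $D_{\rm qc}(X)$, which implies (i).

*Condition (ii).* The functor $R^1f_*$ is right exact and $\mathcal M$ is globally generated. So $R^1f_*\mathcal F=0$ implies $R^1f_*(\mathcal M\otimes\mathcal F)=0$. The bundle $E^\vee$ is an extension of $\mathcal M$ by $f^*W^\vee$, so it also implies $R^1f_*(E^\vee\otimes\mathcal F)=0$. Apply this to $\mathcal F=\mathcal O_X$ and $\mathcal F=E$.

*Condition (iii).* On a general fibre, the self-dual bundle $T\otimes T^\vee$ has no $H^1$. It is therefore a sum of line bundles of degrees $-1$, $0$ and $1$. The bundle $\omega_X^2$ has degree $-4$ on that fibre. Hence
$$H^2\bigl(X,T\otimes T^\vee\otimes\omega_X^{-1}(j)\bigr)^*=H^0\bigl(X,T\otimes T^\vee\otimes\omega_X^2(-j)\bigr)=0 .$$

Proposition 3.1 now gives $\operatorname{Rdim}X=2$. ∎

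### Proof of Theorem B(2)

Let $n\ge2$, and let $\pi:X\to\mathbb P^n$ be the blow-up of a finite set $Z$. Let $E$ be the total exceptional divisor and $H$ the pullback of a hyperplane. Then $\omega_X^{-1}=\mathcal O((n+1)H-(n-1)E)$. We use the following standard facts.

- $R\pi_*\mathcal O(tE)=\mathcal O$ for $0\le t\le n-1$, and $R\pi_*\mathcal O(-tE)=I_Z^t$ for $t\ge0$.
- $\mathcal O_E(tE)$ has no higher cohomology for $t\le n-1$, and no cohomology at all for $1\le t\le n-1$.

For $1\le s\le n-1$, put
$$U_s=\operatorname{Fib}\bigl(\mathcal O\to\mathcal O(sE)\bigr)=\mathcal O_{sE}^\vee .$$
This is an iterated extension of the objects $\mathcal O_E(tE)[-1]$ for $1\le t\le s$. Set
$$T=\bigoplus_{a=0}^n\mathcal O(aH)\oplus\bigoplus_{s=1}^{n-1}U_s .$$
It generates $D^b(X)$ by Orlov's blow-up formula [Or2].

We apply Proposition 3.1 with $Y$ a point and $b=1$. We must show that $\operatorname{RHom}(T,T)$ lies in degrees $\le0$, and that the twisted complex $\operatorname{RHom}(T,T\otimes\omega_X^{-1})$ lies in degrees $\le1$. There are four cases.

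*From $\mathcal O(aH)$ to $\mathcal O(a'H)$.* The untwisted complex is $R\Gamma(\mathbb P^n,\mathcal O(a'-a))$, which lies in degree $0$. The twisted one is $R\Gamma(\mathbb P^n,I_Z^{n-1}(a'-a+n+1))$, which lies in degrees $\le1$.

*From $\mathcal O(aH)$ to $U_s$.* By the filtration of $U_s$, the untwisted complex vanishes and the twisted one lies in degree $1$.

*From $U_s$ to $\mathcal O(aH)$.* We have $\operatorname{RHom}(U_s,V)=R\Gamma(V\otimes\mathcal O_{sE})$. Filtering $\mathcal O_{sE}$ shows that this lies in degree $0$ whenever $V=\mathcal O(aH+tE)$ with $t\le n-1$. This covers both complexes.

*From $U_s$ to $U_{s'}$.* By the previous case, both complexes are fibres of maps between vector spaces in degree $0$. So they lie in degrees $\le1$. In the untwisted case the map is $H^0(\mathcal O_{sE})\to H^0(\mathcal O_{sE}(s'E))$. It is surjective, because $\pi_*\mathcal O=\pi_*\mathcal O(s'E)$ and $R^1\pi_*\mathcal O((s'-s)E)=0$. ∎

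## 4. Products of curves over $\overline{\mathbb Q}$

In this section $k=\mathbb C$. Let $\mathcal T$ and $\mathcal T'$ be categories as in Theorem A. Call $\mathcal T$ a *retract* of $\mathcal T'$ if there are kernels $F:\mathcal T\to\mathcal T'$ and $F'':\mathcal T'\to\mathcal T$ such that $\Delta$ is a direct summand of $F''F$.

This relation is transitive and compatible with tensor products. It implies $\operatorname{Ddim}\mathcal T\le\operatorname{Ddim}\mathcal T'$, because $N\mapsto F''NF$ is exact and takes product kernels to product kernels. We use three kinds of retract.

1. An admissible subcategory is a retract of the ambient category.
2. If $f:Y\to X$ is a surjection of smooth projective varieties of the same dimension, then $D^b(X)$ is a retract of $D^b(Y)$. Indeed, the composite $\mathcal O_X\to Rf_*\mathcal O_Y\to Rf_*\omega_{Y/X}\to\mathcal O_X$ is multiplication by $\deg f$.
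3. If a finite group $\Gamma$ acts on $Y$, then $D^b(Y)$ and $D^b([Y/\Gamma])$ are retracts of each other. Indeed, for the quotient map $p$ we have $p^*p_*=\bigoplus_{\gamma}\gamma^*$ and $p_*p^*=-\otimes\mathbb C[\Gamma]$.

Write $A_r$ and $D_4$ for the path algebras of the corresponding Dynkin quivers. Write $\mathbb X(2,3,r)$ for the orbifold projective line with three orbifold points, of orders $2$, $3$ and $r$. We use the following known result.

> For $r\ge7$ there is a fully faithful exact functor $D^b(\mathbb X(2,3,r))\to D^b(A_2\otimes A_{r-1})$.

It combines Orlov's theorem on graded singularity categories [Or3] with the identification of the maximally graded singularity category of $x^2+y^3+z^r$ with $D^b(A_2\otimes A_{r-1})$. Both ingredients are given in the required form by Kussin, Lenzing and Meltzer [KLM].

The orbifold $\mathbb X(2,3,r)$ has a tilting bundle whose endomorphism algebra has finite global dimension. The image of this bundle generates an admissible subcategory with the same dg Morita type. So $D^b(\mathbb X(2,3,r))$ is a retract of $D^b(A_2\otimes A_{r-1})$.

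**Lemma 4.1.** *If $C$ is a smooth projective curve defined over $\overline{\mathbb Q}$, then $D^b(C)$ is a retract of $D^b(A_2\otimes A_{r-1})$ for some $r$.*

*Proof.* By Belyi's theorem [Be], there is a finite map $C\to\mathbb P^1$ branched only over $0,1,\infty$. Choose $m\ge4$ divisible by all its ramification indices. The Fermat curve of degree $m$ covers $\mathbb P^1$ with index exactly $m$ over these three points, and is unramified elsewhere.

Let $C'$ be a component of the normalized fibre product of the two covers. By Abhyankar's lemma, $C'\to\mathbb P^1$ has index exactly $m$ at every point over $0,1,\infty$.

Compose with the quotient of $\mathbb P^1$ by the group $S_3$ permuting $0,1,\infty$. The resulting cover has three branch points, with indices exactly $2$, $3$ and $2m$. Its Galois closure $C''$ has the same indices. If $\Gamma$ is the Galois group, then $[C''/\Gamma]=\mathbb X(2,3,2m)$. Since $C''$ surjects onto $C$, the lemma follows from (2) and (3) in the list above. ∎

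**Proposition 4.2.** *If $C_1,\dots,C_n$ are smooth projective curves defined over $\overline{\mathbb Q}$, then*
$$\operatorname{Ddim}(C_1\times\cdots\times C_n)\le\lceil3n/2\rceil .$$

*Proof.* By Lemma 4.1, the derived category of the product is a retract of the derived category of
$$A_2^{\otimes n}\otimes A_{r_1-1}\otimes\cdots\otimes A_{r_n-1}.$$
The algebra $A_2\otimes A_2$ is derived equivalent to $D_4$. (Such regroupings of Dynkin factors are used in [BFK, El].) So the displayed algebra is derived equivalent to a tensor product of $\lceil n/2\rceil+n$ path algebras. Each path algebra has diagonal dimension at most $1$, by its standard bimodule resolution. Diagonal dimension is subadditive under tensor products [EL]. ∎

### Proof of the rest of Theorem B

A surface as in part (3) has $\operatorname{Ddim}\le3$, by Proposition 4.2 and the second kind of retract. Theorem A and (1) give $\operatorname{Rdim}=2$.

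Let $X$ be an abelian $n$-fold defined over $\overline{\mathbb Q}$. Choose $n$ curves over $\overline{\mathbb Q}$ through the origin, smooth there, whose tangent lines span the tangent space. The sum map from the product of their normalizations to $X$ is surjective. Hence $\operatorname{Ddim}X\le\lceil3n/2\rceil$, and Theorem A gives $\operatorname{Rdim}X\le\lceil3n/2\rceil-1$. For $n=2$ this is $2$.

Finally, let $X$ be an abelian surface defined over $\overline{\mathbb Q}$. The McKay correspondence [BKR] gives a Fourier–Mukai equivalence between its Kummer surface and $[X/\pm1]$. By the third kind of retract, the Kummer surface has $\operatorname{Ddim}\le3$, and Theorem A applies again. ∎

## 5. Proof of Theorem C

Here we replace the standard $t$-structure by a family of singly generated ones, and use a different member in each cohomological degree.

Fix $X\subset\mathbb P^N$ and work in $D_{\rm qc}(X)$. Choose $e\ge0$ with $H^{i}(X,\mathcal O(j))=0$ for all $i>0$ and $j\ge e$. Let $\mathcal A_w$ be the cocomplete aisle generated by the sheaves $\mathcal O(-j)$ with $j\le w$; it exists by [AJS]. By the Koszul complex, it is generated by the single object $\bigoplus_{j=w-N}^w\mathcal O(-j)$. We have
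$$\mathcal A_w^\perp=\{B: H^i(X,B(j))=0\text{ for all }i\le0,\ j\le w\}.$$

**Lemma 5.1.** *There is a constant $c\ge0$ such that for all $w$:*

*(a) $D^{\le-n}\subset\mathcal A_w\subset D^{\le0}$. In particular, truncation for $\mathcal A_w$ preserves bounded complexes.*

*(b) Every $V\in\mathcal A_w$ fits in a triangle $P\to V\to V'$, where $P$ is a direct sum of copies of $\mathcal O(-w-e-N)$ and $V'\in\mathcal A_{w+c}[1]$.*

*(c) $\operatorname{Hom}(B,V[n])=0$ for all bounded $B\in\mathcal A_{w+c}^\perp$ and all bounded $V\in\mathcal A_w$.*

*Proof.* On the affine open set where a homogeneous coordinate is nonzero, the sections of $\mathcal H^i(B)$ are $\varinjlim_jH^i(X,B(j))$. We use this to pass from hypercohomology to cohomology sheaves.

Let $B\in\mathcal A_w^\perp$. The Koszul complex on high powers of the coordinates resolves any $B(j)$ by sums of twists $B(j')$ with $j'\le w$, placed in degrees $-N,\dots,0$. Hence $\mathcal A_w^\perp\subset D^{\ge1-N}$. It follows that $D^{\le-N}\subset\mathcal A_w$.

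Put
$$\mathcal R_w=\{V:H^i(X,V(j))=0\text{ for all }i>0,\ j\ge w\}\subset D^{\le0}.$$
This class is closed under sums, extensions and $[1]$. So $\mathcal A_w\subset\mathcal R_{w+e}$.

Let $V\in\mathcal R_w$. The Koszul complex shows that $H^0(V(j-1))^{N+1}\to H^0(V(j))$ is onto for $j>w+N$. Therefore
$$\operatorname{Cone}\Bigl(H^0(V(w+N))\otimes\mathcal O(-w-N)\to V\Bigr)\in\mathcal R_{w+N+e}[1]. \tag{6}$$
Put $c_0=N(N+e)$. Applying (6) $N$ times gives the following description.

> **(∗)** Every $V\in\mathcal R_w$ is an iterated extension of an object of $D^{\le-N}$ and of direct sums of objects $\mathcal O(-j)[t]$ with $j\le w+c_0$ and $0\le t<N$.

Thus $\mathcal R_w\subset\mathcal A_{w+c_0}$. Since $D^{\le-n}\subset\mathcal R_w$ for every $w$, we get (a). Together with (6), we also get (b) for $c$ large.

For (c), apply (∗) to $V\in\mathcal R_{w+e}$. The piece in $D^{\le-N}$ is bounded. It contributes nothing, because $B\in D^{\ge1-N}$ and quasi-coherent sheaves on $X$ have injective dimension at most $n$.

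For the other pieces, let $W$ be any vector space. Grothendieck duality gives
$$\operatorname{Hom}\bigl(B,W\otimes\mathcal O(-j)[t+n]\bigr)=\operatorname{Hom}_k\bigl(\operatorname{Hom}(\omega_X^{-1}(-j)[t],B),\,W\bigr).$$
By Serre vanishing and the inclusion $\mathcal R_w\subset\mathcal A_{w+c_0}$, we have $\omega_X^{-1}\in\mathcal A_{c_1}$ for some $c_1$. So the right side vanishes once $c\ge e+c_0+c_1$. ∎

Write $B\to\tau_{w,m}B$ for the truncation of $B$ into $(\mathcal A_w[m])^\perp$. Its fibre lies in $\mathcal A_w[m]$.

**Lemma 5.2.** *Given integers $w,m$ and a perfect complex $G$, there are an integer $w'$ and a perfect complex $G'$ with the following property. Every $G'$-ghost $f:B\to B'$ induces a $G$-ghost*
$$\bar f:\tau_{w,m}B\to\tau_{w',m+1}B'$$
*compatible with the truncation maps.*

*Proof.* By shifting, assume $m=0$. We first construct $w'\ge w+c$ and, for each $i$, a triangle of perfect complexes
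$$Y_i\to G[i]\to Z_i,\qquad Z_i\in\mathcal A_{w'}[1],$$
such that every map from $G[i]$ to an object of $\mathcal A_w[1]$ vanishes on $Y_i$.

For $i\ll0$ there are no nonzero such maps, and we take $Y_i=G[i]$. For $i\gg0$ we take $Y_i=0$, using Lemma 5.1(a).

For each of the finitely many remaining $i$, choose $r$ with $\operatorname{Hom}(G[i],D^{\le-r-1})=0$. Apply Lemma 5.1(b) $r$ times. It shows that every map from $G[i]$ to an object of $\mathcal A_w[1]$ factors through an iterated extension of $r$ objects, where the $t$-th object is a direct sum of copies of
$$P_t=\mathcal O(-w-tc-e-N)[t+1],\qquad 0\le t<r.$$
Put $P=\bigoplus_tP_t$, and define
$$Y^0=G[i],\qquad Y^{l+1}=\operatorname{Fib}\bigl(Y^l\to\operatorname{Hom}(Y^l,P)^*\otimes P\bigr).$$
By compactness, $Y^{l+1}\to Y^l$ kills every map from $Y^l$ to a direct sum of copies of the $P_t$. So $Y_i:=Y^r\to G[i]$ kills every map to such an iterated extension. Its cone $Z_i$ is an iterated extension of finite sums of copies of $P$. It therefore lies in $\mathcal A_{w'}[1]$ for $w'$ large.

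Let $G'$ be the sum of $\mathcal O(-w-e-N)$, $G$, and these finitely many $Y_i$. Let $f$ be a $G'$-ghost, and let $V\to B\to\tau_{w,0}B$ be the truncation triangle. By Lemma 5.1(b), the composite $V\to B\to B'$ factors through an object of $\mathcal A_{w'}[1]$. It therefore vanishes in $\tau_{w',1}B'$, and $\bar f$ exists.

Take any $x:G[i]\to\tau_{w,0}B$. Its composite with $\tau_{w,0}B\to V[1]$ vanishes on $Y_i$. So $x|_{Y_i}$ lifts to $B$, and $f$ kills the lift. Hence $\bar fx$ factors through $Z_i$. But $\operatorname{Hom}(Z_i,\tau_{w',1}B')=0$, so $\bar fx=0$. ∎

*Proof of Theorem C.* Put $\ell=2n-1$. We prove the following statement for all $m\ge n-1$, by induction on $m$.

> **(P$_m$)** There are an integer $w_m$ and a perfect complex $Q_m$ such that every composite of $\ell$ $Q_m$-ghosts $B_0\to\cdots\to B_\ell$ between bounded complexes, with $B_0\in\mathcal A_0\cap(\mathcal A_{w_m}[m])^\perp$, is zero.

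*The case $m=n-1$.* Take $Q_{n-1}=\bigoplus_{0\le t<\ell}\mathcal O(-tc-e-N)$. By $\ell$ applications of Lemma 5.1(b), the composite factors through a bounded object of $\mathcal A_{\ell c}[\ell]$. Since $\ell=(n-1)+n$, Lemma 5.1(c) shows that it vanishes if we take $w_{n-1}=(\ell+1)c$.

*The step from $m$ to $m+1$.* Put $v_0=w_m$, and apply Lemma 5.2 $\ell$ times with $G=Q_m$. We obtain integers $v_1,\dots,v_\ell$ and a perfect complex $Q_{m+1}$ such that every chain of $Q_{m+1}$-ghosts $B_0\to\cdots\to B_\ell$ induces a chain of $Q_m$-ghosts
$$\bar B_0\to\cdots\to\bar B_\ell,\qquad \bar B_t=\tau_{v_t,m+t}B_t .$$
Put $w_{m+1}=v_\ell+c$. Suppose that the $B_t$ are bounded and that $B_0\in\mathcal A_0\cap(\mathcal A_{w_{m+1}}[m+1])^\perp$.

The cone of $B_0\to\bar B_0$ lies in
$$\mathcal A_{v_0}[m+1]\subset D^{\le-n}\subset\mathcal A_0 .$$
Hence $\bar B_0\in\mathcal A_0\cap(\mathcal A_{w_m}[m])^\perp$. By (P$_m$), the composite $\bar B_0\to\bar B_\ell$ is zero.

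So $B_0\to B_\ell$ factors through the fibre of $B_\ell\to\bar B_\ell$. Since $n\ge2$, we have $\ell\ge n+1$, and this fibre is a bounded object of
$$\mathcal A_{v_\ell}[m+\ell]\subset\mathcal A_{v_\ell}[m+1+n].$$
By Lemma 5.1(c), every map from $B_0$ to it vanishes. This proves (P$_{m+1}$).

Finally, let $A\in D^b(X)$ have cohomology in an interval of length $a$. After a shift, the interval is $[-n-a,-n]$. Put $m=n+a+1$. Lemma 5.1(a) gives $A\in\mathcal A_0\cap(\mathcal A_{w_m}[m])^\perp$. By (P$_m$) and the converse ghost lemma, $A\in\langle Q_m\rangle_{2n-1}$. So we may take $G_a=Q_{n+a+1}$. ∎
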